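\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\lexc}{\leq_{\operatorname{exc}}}
\allowdisplaybreaks

\begin{document}

\title[A defect relation for closed subschemes]{A defect relation for closed subschemes and entire curves on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a defect relation for closed subschemes which takes advantage of transversality. On a projective threefold, it lowers the bound on the total defect of transversal hypersurfaces of large degree from Ru's value $4$ to $2+\epsilon$, for all entire curves outside finitely many algebraic curves. We also show that on an $n$-fold, $n\geq 3$, all entire curves omitting $2n-3$ transversal divisors in high multiples of arbitrary ample classes lie in finitely many algebraic curves. For such divisors this gives the logarithmic Green--Griffiths--Lang conjecture for threefolds with three boundary components, and Levin's Picard-type conjecture in dimensions $3$, $4$ and $5$. No genericity is assumed. The proofs combine a new, stable form of the Eremenko--Sodin theorem with the recent Second Main Theorem of Guo, Hou and Xie on surfaces.
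\end{abstract}

\maketitle

\section{Introduction}

Cartan's Second Main Theorem, like its arithmetic counterpart due to Schmidt, has been carried over from hyperplanes to much more general targets with the same constant $n+1$. The following form is due to Ru \cite{Ru} for hypersurfaces, and to Heier and Levin \cite{HL} for closed subschemes. Throughout, varieties are complex and an \emph{entire curve} is a non-constant holomorphic map from $\CC$.

\begin{theorem}[Ru, Heier--Levin]\label{HLthm}
Let $A$ be an ample divisor on a projective variety $X$ of dimension $n$, and let $f$ be a Zariski dense entire curve in $X$. For proper closed subschemes $Y_1,\ldots,Y_q$ and $\epsilon>0$,
\[
\int_0^{2\pi}\max_J\sum_{j\in J}\epsilon_{Y_j}(A)\lambda_{Y_j}(f(re^{i\theta}))\frac{d\theta}{2\pi}\lexc (n+1+\epsilon)T_{f,A}(r),
\]
where $J$ runs over the index sets of subfamilies in general position.
\end{theorem}

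Here $\lambda_Y$ is a Weil function, $\epsilon_Y(A)$ is a Seshadri constant, and $\lexc$ allows an exceptional set of radii of finite measure. In particular, divisors $D_j\equiv d_jA$ in general position have total defect $\sum_j\delta_f(D_j)\leq n+1$.

Theorem \ref{HLthm} makes no distinction between a smooth hypersurface of degree $d$ and a hyperplane taken $d$ times. The central problem of the subject is to make this distinction. If $X$ is smooth, $A$ is very ample and $\sum D_j$ has simple normal crossings, then Griffiths' conjecture \cite{Gr}, which corresponds to Vojta's conjecture in arithmetic, predicts that $\sum_j d_j\delta_f(D_j)\leq n+1$. Proofs of Vojta's conjecture have just been announced (see \cite{OAI} and \cite[\S1]{GHX1}), so we consider only entire curves. For these, Guo, Hou and Xie have settled the case of surfaces in a recent preprint \cite[Theorem 1.2]{GHX2}.

\begin{theorem}[Guo--Hou--Xie]\label{GHX}
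Let $S$ be a smooth projective surface, $D$ a reduced simple normal crossings divisor on $S$, $H$ an ample divisor, and $\epsilon>0$. There is a proper Zariski-closed subset $Z\supset D$ of $S$ such that every entire curve $g$ in $S$ not contained in $Z$ satisfies
\[
T_{g,K_S+D}(r)\lexc N^{(1)}_g(r,D)+\epsilon T_{g,H}(r),
\]
where $N^{(1)}_g$ counts without multiplicity.
\end{theorem}

In dimension $n\geq3$, much is known for \emph{general} hypersurfaces of high degree (see, e.g., \cite{HVX}). For arbitrary transversal hypersurfaces we know of no bound smaller than $n+1$. The closest results concern exactly $n+1$ hypersurfaces in $\PP^n$, not all hyperplanes. Noguchi, Winkelmann and Yamanoi \cite{NWY} showed that a Zariski dense entire curve cannot omit them, and the strict inequality $\sum\delta_f(D_j)<n+1$ was proved in \cite{CHSX} and \cite{RW}.

Our main theorem is a defect relation whose constant depends only on how many of the targets are needed to cut out a smooth curve.

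\begin{theorem}\label{mthm}
Let $1\leq k\leq \ell$ be integers and let $\epsilon>0$. There is a constant $c=c(k,\ell,\epsilon)>0$ with the following property. Let $A$ be a very ample divisor on a projective variety $X$. Let $Y_1,\ldots,Y_q$ be proper closed subschemes of $X$ such that the scheme-theoretic intersection of any $k+1$ of them is smooth of dimension at most one, or empty. Put $\gamma_j=\min\{c,\epsilon_{Y_j}(A)\}$. Then there is a Zariski-closed subset $Z\subset X$ of dimension at most one such that
\begin{equation}\label{maineq}
\liminf_{r\to\infty}\frac{1}{T_{f,A}(r)}\int_0^{2\pi}\max_{|J|\leq \ell}\sum_{j\in J}\gamma_j\lambda_{Y_j}(f(re^{i\theta}))\frac{d\theta}{2\pi}\leq 2k+\epsilon
\end{equation}
for every entire curve $f$ contained neither in $Z$ nor in any $Y_j$.
\end{theorem}

Call divisors on a smooth variety \emph{transversal} if they are smooth and their sum is a reduced simple normal crossings divisor. For transversal divisors on an $n$-fold we may take $k=n-2$.

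\begin{corollary}\label{defcor}
Let $n\geq3$ and $\epsilon>0$. There is an integer $d_0=d_0(n,\epsilon)$ with the following property. Let $A$ be a very ample divisor on a smooth projective variety $X$ of dimension $n$, and let $D_j\equiv d_jA$, $j=1,\ldots,q$, be transversal divisors with $d_j\geq d_0$. Then there is a finite union $Z$ of algebraic curves in $X$ such that
\[
\sum_{j=1}^q\delta_f(D_j)\leq 2n-4+\epsilon
\]
for every entire curve $f$ contained neither in $Z$ nor in any $D_j$.
\end{corollary}

Thus the bound $4$ becomes $2+\epsilon$ on threefolds, and the bound $5$ becomes $4+\epsilon$ on fourfolds. The degree $d_0$ depends neither on $X$ nor on $q$, and $f$ need not be Zariski dense.

For omitted divisors, the numerical classes need not be proportional.

\begin{theorem}\label{omitthm}
Let $k$ and $\Lambda$ be positive integers. There are constants $d_0$ and $\eta>0$, depending only on $k$ and $\Lambda$, with the following property. Let $A$ be a very ample divisor on a smooth projective variety $X$. Let $D_1,\ldots,D_{2k+1}$ be effective divisors such that the scheme-theoretic intersection of any $k+1$ of them is smooth of dimension at most one, or empty. Suppose that $D_j-d_jA$ and $\Lambda d_jA-D_j$ are nef for some integers $d_j\geq d_0$. Then there is a Zariski-closed subset $Z\subset X$ of dimension at most one such that
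\[
\limsup_{r\to\infty}\sum_{j=1}^{2k+1}\frac{N_f(r,D_j)}{d_jT_{f,A}(r)}\geq\eta
\]
for every entire curve $f$ contained neither in $Z$ nor in any $D_j$.
\end{theorem}

\begin{corollary}\label{omitcor}
Let $X$ be a smooth projective variety of dimension $n\geq3$ and let $L_1,\ldots,L_{2n-3}$ be ample divisors on $X$. There is an integer $e_0$ such that, for all transversal divisors $D_j\equiv e_jL_j$ with $e_j\geq e_0$, the entire curves in $X\setminus\bigcup_jD_j$ lie in a finite union of algebraic curves.
\end{corollary}

For $n=3$ this is the strong form of the logarithmic Green--Griffiths--Lang conjecture for the complement of any three such divisors. If the $L_j$ are numerically independent and $X$ is simply connected, this complement has no non-constant map to a semi-abelian variety, so the method of \cite{NWY} does not apply to it.

Levin \cite[\S5]{Lev} conjectured that the entire curves omitting $n+2$ ample divisors in general position lie in a proper subvariety. Autissier \cite{Aut} proved this for $2n$ properly intersecting ample divisors. Since $2n-3\leq n+2$ for $n\leq5$, Corollary \ref{omitcor} proves the conjecture in dimensions $3$, $4$ and $5$ for transversal divisors in high multiples of any ample classes.

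These results fall short of Griffiths' conjecture. They say nothing about a single hypersurface, and for Zariski dense curves Corollary \ref{defcor} improves on Theorem \ref{HLthm} only when $n\leq4$. Moreover, our constants come from a compactness argument and are not explicit.

The constant $2k$ goes back to Eremenko and Sodin \cite{ES}. They showed by potential theory that hypersurfaces, no $k+1$ of which meet, have total defect at most $2k$. Most of our work goes into proving that their bound is stable, uniformly in the number of targets. The targets may meet in any way, provided that the curve does not come too close to the $(k+1)$-fold intersections.

\begin{theorem}\label{stable}
Let $1\leq k\leq\ell$ be integers and let $\epsilon>0$. There is a constant $\eta=\eta(k,\ell,\epsilon)>0$ with the following property. Let $A$ be an ample divisor on a projective variety $X$, let $Y_1,\ldots,Y_q$ be closed subschemes, and let $\gamma_j$ be real numbers with $0<\gamma_j\leq\epsilon_{Y_j}(A)$. If an entire curve $f$, contained in no $Y_j$, satisfies
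\begin{equation}\label{smalleq}
\int_0^{2\pi}\max_{|J|=k+1}\min_{j\in J}\gamma_j\lambda_{Y_j}(f(re^{i\theta}))\frac{d\theta}{2\pi}\lexc\eta T_{f,A}(r),
\end{equation}
then \eqref{maineq} holds. (If $q\leq k$, condition \eqref{smalleq} is vacuous.)
\end{theorem}

To verify \eqref{smalleq}, we project to the plane and deduce from Theorem \ref{GHX} that the proximity of $f$ to smooth curves is at most $4T_{f,A}$, whatever their degrees. This is our only use of \cite{GHX2}. Theorem \ref{stable} is independent of that preprint, while the other results above depend on it.

Section \ref{background} collects notation and standard facts. Theorem \ref{stable} is proved in Section \ref{stablesec}, and Theorem \ref{mthm} and Corollary \ref{defcor} in Section \ref{mainsec}. Section \ref{omitsec} treats Theorem \ref{omitthm} and Corollary \ref{omitcor}.

\section{Background material}\label{background}

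We refer to \cite{Yam} for Nevanlinna theory with closed subschemes as targets. Weil functions are defined up to $O(1)$, and we choose them non-negative. Up to $O(1)$, they are compatible with pullback and with inclusion of subschemes, and $\lambda_{Y\cap Y'}=\min\{\lambda_Y,\lambda_{Y'}\}$. The mean of $\lambda_Y\circ f$ over $|z|=r$ is denoted by $m_f(r,Y)$. For an effective Cartier divisor $D$ not containing $f$, the First Main Theorem reads
\[
m_f(r,D)+N_f(r,D)=T_{f,D}(r)+O(1).
\]
If $D$ is ample, its defect is $\delta_f(D)=\liminf_{r\to\infty}m_f(r,D)/T_{f,D}(r)$.

\begin{definition}[{\cite{HL}}]
Let $\pi:\tilde X\to X$ be the blowing-up along $Y$, and let $E$ be the Cartier divisor defined by $\pi^{-1}\II_Y\cdot\OO_{\tilde X}$. The \emph{Seshadri constant} $\epsilon_Y(A)$ is the supremum of the rational $\gamma\geq0$ for which $\pi^*A-\gamma E$ is nef.
\end{definition}

If $A$ is ample and $D\equiv dA$, then $\epsilon_D(A)=1/d$. For a function $v$ on $\CC$ we write
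\[
\bar v(t)=\int_0^{2\pi}v(e^{t+i\theta})\frac{d\theta}{2\pi},\qquad t\in\RR.
\]
If $v\not\equiv-\infty$ is subharmonic, then $\bar v$ is finite, convex and non-decreasing. Seshadri constants enter our arguments through the following lemma.

\begin{lemma}\label{potlem}
Let $A$ be ample and let $f$ be an entire curve in $X$. There is a smooth subharmonic function $U$ on $\CC$, with $\bar U\geq0$ and $\bar U(t)=T_{f,A}(e^t)+O(1)$ for $t\geq0$, which has the following property. If $Y$ does not contain $f$ and $0<\gamma<\epsilon_Y(A)$, then there is a subharmonic function $h\leq U$ on $\CC$, harmonic in the unit disc, such that
\[
\gamma\lambda_Y\circ f=U-h+O(1)\quad\text{on }|z|\geq1.
\]
\end{lemma}

\begin{proof}
Give $\OO_X(A)$ a root of a Fubini--Study metric. Let $e$ be a nowhere vanishing holomorphic section of $f^*\OO_X(A)$ with $\|e(0)\|=1$, and put $U=-\log\|e\|$. The assertions on $\bar U$ follow from Jensen's formula.

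Choose a rational $\gamma'$ with $\gamma<\gamma'<\epsilon_Y(A)$. Then $\pi^*A-\gamma'E$ is ample. For $N$ sufficiently large and divisible, $N(\pi^*A-\gamma'E)$ is base point free and $\pi_*\OO_{\tilde X}(-N\gamma'E)=\II_Y^{N\gamma'}$ (cf.\ \cite[\S3]{HL}). Hence there are sections $s_i$ of $\OO_X(NA)$, with $\|s_i\|\leq1$, whose common zero scheme pulls back to $N\gamma'E$. Write $f^*s_i=g_ie^N$ and $h'=\frac1N\log\max_i|g_i|$. Then $h'\leq U$ and $\gamma'\lambda_Y\circ f=U-h'+O(1)$. Put $h=(1-\gamma/\gamma')U+(\gamma/\gamma')h'$. Finally, replace $h$ in the unit disc by the Poisson integral of its boundary values, and subtract a constant to restore the inequality $h\leq U$.
\end{proof}

We end this section with three standard facts of analysis in the plane (see \cite{Ran,Mat}). We write $\Delta$ for the distributional Laplacian, $B(a,r)$ for an open disc, and $|E|$ for Lebesgue measure. Integrals with no measure indicated are with respect to Lebesgue measure.

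\begin{itemize}
\item[(A)] Let $\Omega$ be a bounded domain. If $v_i$ is bounded in $L^1(\Omega)$ and $\Delta v_i\leq\mu_i$, where the $\mu_i$ are positive measures of bounded mass, then a subsequence of $v_i$ converges in $L^1_{\rm loc}(\Omega)$. Indeed, the logarithmic potentials of the $\mu_i$ are relatively compact in $L^1(\Omega)$, and subtracting them leaves superharmonic functions bounded in $L^1(\Omega)$.

\item[(B)] There is an absolute constant $C_0\geq1$ such that, if $Q$ is a square with center $a$ and side $\rho$, and $s\geq0$ is superharmonic on $B(a,2\rho)$, then
\[
\left(\frac1{|Q|}\int_Qs^2\right)^{1/2}\leq C_0\inf_Qs.
\]
This weak Harnack inequality holds for positive harmonic functions, and for the Green function of the disc uniformly in its pole. The general case follows from the Riesz decomposition and Minkowski's inequality.

\item[(C)] Let $\sigma$ be a positive Radon measure, and $\beta$ a signed Radon measure whose absolutely continuous part with respect to $\sigma$ is $a\sigma$. For $\sigma$-almost every $z$,
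\[
\lim_{r\to0}\frac{|\beta-a(z)\sigma|(B(z,r))}{\sigma(B(z,r))}=0
\quad\text{and}\quad
\liminf_{r\to0}\frac{\sigma(B(z,r))}{r^2}>0.
\]
\end{itemize}

\section{Proof of Theorem \ref{stable}}\label{stablesec}

For non-negative functions $u_1,\ldots,u_q$, we denote by $u_{(1)}\geq u_{(2)}\geq\cdots$ their pointwise decreasing rearrangement, with $u_{(i)}=0$ for $i>q$. We first prove a local inequality, and then apply it at well-chosen radii and scales.

The starting point is the case $u_{(k+1)}=0$, which is essentially the main lemma of \cite{ES}. We include a proof by rescaling, in the spirit of the treatment of triple points of harmonic measure in \cite{TV}.

\begin{lemma}\label{exact}
Let $u_1,\ldots,u_q\geq0$ be locally integrable functions on a plane domain, whose Laplacians are signed Radon measures. Suppose that $u_{(k+1)}=0$ almost everywhere.
\begin{enumerate}
\item[(a)] No non-zero positive measure $\sigma$ satisfies $\sigma\leq(\Delta u_j)^+$ for $2k+1$ indices~$j$.
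\item[(b)] If $\mu$ is a positive Radon measure and $\Delta u_j\leq\mu$ for all $j$, then $\sum_j\Delta u_j\leq2k\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $\sigma$ exists. We may assume that $q=2k+1$. The density $a_j$ of $\Delta u_j$ with respect to $\sigma$ is at least $1$ almost everywhere. Choose $z_0$ such that, for all $j$, we have $1\leq a_j(z_0)<\infty$ and (C) holds at $z_0$ for $\Delta u_j$. By the second assertion of (C), there are $r_i\to0$ with $\sigma(B(z_0,2r_i))\leq8\sigma(B(z_0,r_i))$. On $B=B(0,2)$ put
\[
v_{j,i}(z)=\frac{u_j(z_0+r_iz)}{a_j(z_0)\,\sigma(B(z_0,r_i))}.
\]
Up to an error tending to zero in total variation, $\Delta v_{j,i}$ is a positive measure $\sigma_i$ independent of $j$, with $\sigma_i(B(0,1))=1$ and $\sigma_i(B)\leq8$.

Let $P_{j,i}$ be the convolution of $\Delta v_{j,i}|_B$ with $\frac1{2\pi}\log|z|$. Along a subsequence, $P_{j,i}$ converges in $L^1(B)$ and almost everywhere to a function $P$ independent of $j$. The measure $\Delta P$ has mass at least $1$ on the closed unit disc.

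The functions $g_{j,i}=v_{j,i}-P_{j,i}$ are harmonic on $B$. Their negative parts are subharmonic and at most $|P_{j,i}|$, hence locally uniformly bounded. By Harnack's principle we may assume that, for each $j$, the sequence $g_{j,i}$ tends locally uniformly either to a harmonic function $g_j$ or to $+\infty$.

For almost every $z$ and every $i$, at least $k+1$ of the numbers $v_{j,i}(z)$ vanish. Therefore, for almost every $z$, we have $g_j(z)=-P(z)$ for at least $k+1$ indices $j$. Distinct harmonic functions agree only on a null set. So, for almost every $z$, these $k+1$ functions $g_j$ are identical. But at most one function can occur $k+1$ times in a list of length at most $2k+1$. Thus $P$ agrees almost everywhere with a single harmonic function, contradicting $\Delta P\neq0$.

(b) Write $(\Delta u_j)^+=\theta_j\mu$ with $0\leq\theta_j\leq1$. Applying (a) to $(\min_{j\in J}\theta_j)\mu$ for $|J|=2k+1$, we see that at $\mu$-almost every point at most $2k$ of the $\theta_j$ are non-zero.
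\end{proof}

To make our constants independent of $q$, we must show that many individually small functions cannot have a large maximum unless they overlap. This is the content of the next lemma, which is proved by a good-$\lambda$ argument of the kind introduced by Burkholder and Gundy.

\begin{lemma}\label{goodlambda}
Let $Q_0$ be a square with center $a$ and side $\rho$, and let $s_1,\ldots,s_q\geq0$ be superharmonic on $B(a,2\rho)$. Then, with $C_1=64kC_0^2$,
\[
\int_{Q_0}s_{(1)}\leq C_1\left(\max_j\int_{Q_0}s_j+\int_{Q_0}s_{(k+1)}\right).
\]
\end{lemma}

\begin{proof}
All level sets are taken inside $Q_0$. Put
\[
\theta=(16kC_0)^{-2},\qquad \alpha=\frac{\sqrt\theta}{C_0},\qquad y_0=\frac{1}{\alpha|Q_0|}\max_j\int_{Q_0}s_j,
\]
and let $y>y_0$. By (B) and Chebyshev's inequality, the set $\{s_j>y\}$ has density at most $\theta$ in $Q_0$. Let $\mathcal Q_j$ be the family of maximal dyadic subsquares of $Q_0$ in which its density exceeds $\theta$. These squares are disjoint and cover $\{s_j>y\}$ up to a null set. By maximality, the density in each of them is at most $4\theta$. By (B), we have $s_j>\alpha y$ on each of them.

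Let $H=\{s_{(k+1)}>\alpha y\}$. The dyadic squares $Q$ with $|Q\cap H|>|Q|/2$ have a union of measure at most $2|H|$. Every other square $Q\in\mathcal Q_j$ satisfies
\[
|Q\cap\{s_j>y\}|\leq4\theta|Q|\leq8\theta|Q\setminus H|.
\]
A point outside $H$ is covered by at most $k$ of the families $\mathcal Q_j$. Summing over $Q$ and $j$ therefore gives
\[
|\{s_{(1)}>y\}|\leq8k\theta\,|\{s_{(1)}>\alpha y\}|+2\,|\{s_{(k+1)}>\alpha y\}|.
\]
Integrating in $y$, we obtain
\[
\int_{Q_0}s_{(1)}\leq y_0|Q_0|+\frac{8k\theta}{\alpha}\int_{Q_0}s_{(1)}+\frac2\alpha\int_{Q_0}s_{(k+1)}.
\]
Since $8k\theta/\alpha=1/2$ and $1/\alpha=16kC_0^2$, the lemma follows.
\end{proof}

\begin{proposition}\label{local}
Let $\Omega$ be a bounded domain, let $\chi\in C_c^\infty(\Omega)$ be non-negative, let $1\leq k\leq\ell$, and let $\tau>0$. There is a constant $C=C(\Omega,\chi,k,\ell,\tau)$ with the following property. Let $\mu$ be a finite positive measure on $\Omega$, and let $u_1,\ldots,u_q\in L^1(\Omega)$ be non-negative, with $\Delta u_j\leq\mu$. Put $\Phi=u_{(1)}+\cdots+u_{(\ell)}$ and $w=u_{(k+1)}$. Then
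\[
\int\Phi\,\Delta\chi\leq2k\int\chi\,d\mu+\tau\left(\mu(\Omega)+\int_\Omega\Phi\right)+C\int_\Omega w.
\]
\end{proposition}

\begin{proof}
Otherwise, for each integer $i\geq1$ there are data $\mu^i,u^i_j,\Phi^i,w^i$ violating the inequality with $C=i$. By homogeneity we may assume that $\mu^i(\Omega)+\int_\Omega\Phi^i=1$. The left-hand side is then bounded, so $\int_\Omega w^i\to0$.

Extend each family by zero functions, and order it so that $\int_\Omega u^i_j$ is non-increasing in $j$. For every $L\geq1$,
\begin{equation}\label{headtail}
\sum_{j\leq L}u^i_j-Lw^i\leq\Phi^i\leq\sum_{j\leq L}u^i_j+\ell\max_{j>L}u^i_j.
\end{equation}
In particular, $\int_\Omega u^i_j\leq1/L+\int_\Omega w^i$ for $j\geq L$.

By (A) and a diagonal argument, we may assume that $\mu^i\to\mu$ vaguely and that $u^i_j\to u_j$ in $L^1_{\rm loc}(\Omega)$ for each $j$. Then $\Delta u_j\leq\mu$, and the minimum of any $k+1$ of the $u_j$ vanishes almost everywhere. Lemma \ref{exact}(b) gives
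\begin{equation}\label{head}
\lim_{i\to\infty}\sum_{j\leq L}\int u^i_j\,\Delta\chi\leq2k\int\chi\,d\mu.
\end{equation}

It remains to bound the tail on the support $K$ of $\chi$. For small $\rho$, cover $K$ by $n_\rho$ squares $Q$ from a grid of mesh $\rho$, such that the concentric discs $B_Q$ of radius $2\rho$ lie in $\Omega$. No point lies in more than $25$ of these discs. Let $G\geq0$ be the Green potential on $B_Q$ with $\Delta G=-\mu^i$. Then $\int_{B_Q}G\leq\rho^2\mu^i(B_Q)$, and each $u^i_j+G$ agrees almost everywhere with a non-negative superharmonic function. Lemma \ref{goodlambda}, applied to these functions for $j>L$, yields
\[
\int_Q\max_{j>L}u^i_j\leq C_1\left(\frac1L+2\int_\Omega w^i+2\rho^2\mu^i(B_Q)\right).
\]
Summing over $Q$, we find that
\[
\limsup_{i\to\infty}\int_K\max_{j>L}u^i_j\leq C_1\left(\frac{n_\rho}L+50\rho^2\right).
\]
This is arbitrarily small if we choose first $\rho$ and then $L$. By \eqref{headtail} and \eqref{head},
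\[
\limsup_{i\to\infty}\int\Phi^i\Delta\chi\leq2k\int\chi\,d\mu.
\]
This contradicts the inequality $\int\Phi^i\Delta\chi>2k\int\chi\,d\mu^i+\tau$.
\end{proof}

Fix once and for all a non-negative $\psi\in C_c^\infty((-3,\frac18))$ such that $\psi''\geq0$ on $[-1,\infty)$ and $\psi''\geq1$ on $[-1,0]$. One obtains such a function by cutting off a suitable convex function to the left of $-1$. Put
\[
b=\sup|\psi''|,\qquad M=2(b+1),\qquad\kappa=\frac1{4M}.
\]
The next lemma says that an unbounded function cannot be almost concave at all scales. It allows us to treat curves of arbitrary growth.

\begin{lemma}\label{growth}
Let $\Psi$ and $R\geq0$ be measurable functions on $\RR$ which are bounded on every half-line $(-\infty,t]$. Let $T$ be non-decreasing with $T(t)\to\infty$. Suppose that, for some $c_1,c_2>0$ and all large $t$, we have $c_1T\leq\Psi\leq c_2T$ and $R\leq c_2T$. If
\begin{equation}\label{concave}
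\int\Psi(t+\delta x)\psi''(x)\,dx\leq\int_{-4}^{1/4}R(t+\delta x)\,dx
\end{equation}
for all $t\in\RR$ and $\delta>0$, then $E=\{t\geq0:R(t)>\kappa\Psi(t)\}$ has infinite measure.
\end{lemma}

\begin{proof}
Suppose that $|E|<\infty$. Choose $t_*\geq0$ such that $T>0$ and the assumed bounds hold on $[t_*,\infty)$. For $m\geq0$ define $t_m$ by $\int_{t_*}^{t_m}\Psi=M^m$, and put $\delta_m=t_m-t_{m-1}$ for $m\geq1$. Then $\sum\delta_m=\infty$, and $\delta_m=o(M^m)$ since $\Psi\to\infty$. Moreover,
\[
c_1T(t_m)\delta_{m+1}\leq M^{m+1}-M^m=M(M^m-M^{m-1})\leq Mc_2T(t_m)\delta_m,
\]
so $\delta_{m+1}\leq c_3\delta_m$ with $c_3=Mc_2/c_1$.

Call $m$ \emph{good} if $\delta_{m+1}\geq\delta_m/2$. For every $p$,
\[
\sum_{m\leq p}\delta_{m+1}\leq\frac12\sum_{m\leq p}\delta_m+c_3\sum_{m\text{ good}}\delta_m.
\]
Hence $\sum_{m\text{ good}}\delta_m=\infty$.

Let $I_m=[t_m-4\delta_m,t_m+\delta_m/4]$. We claim that $|E\cap I_m|=o(\delta_m)$ along some infinite sequence of good $m$. If not, there is an $a>0$ with $|E\cap I_m|\geq a\delta_m$ for all large good $m$. The uncentered maximal function of the indicator of $E$ is then at least $a/5$ on the corresponding intervals $(t_{m-1},t_m)$. These are disjoint and have infinite total length, contradicting the Hardy--Littlewood inequality.

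Let $m\to\infty$ along such a sequence. Since $t_m+\delta_m/2\leq t_{m+1}$,
\[
c_1T(t_m+\delta_m/4)\,\frac{\delta_m}4\leq M^{m+1}.
\]
Thus $R=O(M^m/\delta_m)$ on $I_m$. Treating separately the parts of $I_m$ lying to the left of $t_*$, in $E$, and elsewhere, we get
\[
\int_{I_m}R\leq O(\delta_m)+o(M^m)+\kappa M^{m+1}=\left(\tfrac14+o(1)\right)M^m.
\]
On the other hand, the properties of $\psi$ give
\[
\int\Psi(s)\,\psi''\!\left(\frac{s-t_m}{\delta_m}\right)ds\geq(M^m-M^{m-1})-bM^{m-1}-O(\delta_m)=\left(\tfrac12-o(1)\right)M^m.
\]
This contradicts \eqref{concave} for $t=t_m$ and $\delta=\delta_m$.
\end{proof}

We pass from local inequalities to \eqref{concave} by averaging. From now on,
\[
\Omega=(-3,\tfrac18)\times(-1,1),\qquad\chi(x+iy)=\psi(x)\phi(y),
\]
where $\phi\in C_c^\infty((-1,1))$ is a fixed non-negative function of integral $1$. Given $t$, $\delta$ and a function $v$ on $\CC$, put $v^\theta(z)=v(e^{t+i\theta+\delta z})$. Since $\int\phi''=0$, Fubini's theorem gives
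\begin{equation}\label{av1}
\int_0^{2\pi}\left(\int v^\theta\Delta\chi\right)\frac{d\theta}{2\pi}=\int\bar v(t+\delta x)\psi''(x)\,dx.
\end{equation}
There is also an absolute constant $C_2$ such that, if $v\geq0$ and $V$ is subharmonic with $\bar V\geq0$, then
\begin{equation}\label{av2}
\int_0^{2\pi}\left(\int_\Omega v^\theta+(\Delta V^\theta)(\Omega)\right)\frac{d\theta}{2\pi}\leq C_2\int_{-4}^{1/4}(\bar v+\bar V)(t+\delta x)\,dx.
\end{equation}
For the first term this is immediate. For the second, bound the indicator of $\Omega$ by a fixed non-negative test function $\psi_1(x)\phi_1(y)$, with $\psi_1$ supported in $(-4,\frac14)$, and compute as in \eqref{av1}.

\begin{proof}[Proof of Theorem \ref{stable}]
After replacing $\epsilon$ by $\epsilon/2$ and multiplying all $\gamma_j$ by a number slightly less than $1$, we may assume that $\gamma_j<\epsilon_{Y_j}(A)$. Let $U$ and $h_j$ be given by Lemma \ref{potlem}, and put
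\[
u_j=U-h_j,\qquad\Phi=u_{(1)}+\cdots+u_{(\ell)},\qquad w=u_{(k+1)},\qquad T=\bar U.
\]
Up to $O(1)$, the integrals in \eqref{maineq} and \eqref{smalleq} at $r=e^t$ are $\bar\Phi(t)$ and $\bar w(t)$. Each $\bar h_j$ is bounded below, so $\bar\Phi$ and $\bar w$ lie between $0$ and $qT+O(1)$ on all of $\RR$.

Let $\tau>0$, and let $C$ be the constant of Proposition \ref{local}. Apply that proposition to the functions $u_j^\theta$ and the measure $\mu=\Delta U^\theta$, noting that $\int\chi\,d\mu=\int U^\theta\Delta\chi$. Averaging over $\theta$ by means of \eqref{av1} and \eqref{av2}, we obtain \eqref{concave} with
\[
\Psi=\bar\Phi-2kT,\qquad R=C_2\tau(T+\bar\Phi)+C_2C\bar w.
\]

Suppose that \eqref{maineq} fails. Then $\Psi\geq\epsilon T$ for large $t$, and all hypotheses of Lemma~\ref{growth} hold. By \eqref{smalleq}, we have $\bar w\leq2\eta T$ for $t\geq0$ outside a set of finite measure. Hence, outside a set of finite measure,
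\[
R\leq C_2\left(\tau\left(1+\frac{2k+1}\epsilon\right)+\frac{2C\eta}\epsilon\right)\Psi.
\]
Choose first $\tau$ and then $\eta$ so that the coefficient of $\Psi$ is at most $\kappa$. These choices depend only on $k$, $\ell$ and $\epsilon$, and they contradict Lemma \ref{growth}.
\end{proof}

\section{Proof of Theorem \ref{mthm} and Corollary \ref{defcor}}\label{mainsec}

The bound that Theorem \ref{HLthm} gives for the proximity to a smooth curve deteriorates as the Seshadri constant of the curve decreases. The following bound does not. We write $T_f=T_{f,\OO(1)}$ for curves in projective space.

\begin{proposition}\label{curves}
Let $W_1,\ldots,W_p\subset\PP^N$ be smooth closed subschemes of dimension at most one. There is a Zariski-closed subset $Z\supset\bigcup W_a$ of dimension at most one such that every entire curve $f$ in $\PP^N$ not contained in $Z$ satisfies
\begin{equation}\label{curveeq}
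\int_0^{2\pi}\max_a\lambda_{W_a}(f(re^{i\theta}))\frac{d\theta}{2\pi}\lexc4T_f(r).
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $N\geq3$. Passing to connected components, and replacing each point by a line through it, we may also assume that the $W_a$ are smooth irreducible curves. Let $Z_0$ be the Zariski closure of the union of all entire curves which lie in no $W_a$ and violate \eqref{curveeq}. It suffices to show that $\dim Z_0\leq1$.

Let $\varphi:\PP^N\dashrightarrow\PP^2$ be a general linear projection. Its center misses the $W_a$, and each reduced curve $\Gamma_a=\varphi(W_a)$ has at most nodes as singularities \cite[\S IV.3]{Har}. Thus each pair $(\PP^2,\Gamma_a)$ is log canonical. Let $\pi:S\to\PP^2$ be an embedded resolution of $\bigcup\Gamma_a$ which is an isomorphism over its complement, and let $D$ be the reduced preimage of $\bigcup\Gamma_a$. The divisor $K_{S/\PP^2}$ is effective and supported in $D$. By log canonicity,
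\[
\pi^*\Gamma_a\leq K_{S/\PP^2}+D\qquad\text{for every }a.
\]

Choose an ample divisor $H$ on $S$ of the form $\pi^*\OO(e)-F$, with $F$ effective and exceptional. Apply Theorem \ref{GHX} with $\epsilon=1/(2e)$, and let $\Gamma\subset\PP^2$ be a curve containing the image of the resulting closed subset. Let $g$ be an entire curve in $\PP^2$ not contained in $\Gamma$, with lift $\tilde g$ to $S$. Then $T_{\tilde g,H}\leq eT_g+O(1)$, and
\begin{align*}
\int_0^{2\pi}\max_a\lambda_{\Gamma_a}(g(re^{i\theta}))\frac{d\theta}{2\pi}
&\leq m_{\tilde g}(r,K_{S/\PP^2})+m_{\tilde g}(r,D)+O(1)\\
&\leq T_{\tilde g,K_S+D}(r)-N_{\tilde g}(r,D)+3T_g(r)+O(1)\\
&\lexc\tfrac72T_g(r)+O(1).
\end{align*}
The resulting bound is trivially true if $g$ is a constant map with value outside $\Gamma$.

Now let $f$ be an entire curve not contained in the cone $\overline{\varphi^{-1}(\Gamma)}$, which contains the center of $\varphi$. Then $g=\varphi\circ f$ extends holomorphically to $\CC$, is not contained in $\Gamma$, and satisfies $T_g\leq T_f+O(1)$. Furthermore, $\lambda_{W_a}\leq\lambda_{\Gamma_a}\circ\varphi+O(1)$. Near $W_a$ this holds because $\varphi$ is a morphism there and maps $W_a$ into $\Gamma_a$, and away from $W_a$ the left-hand side is bounded. Hence $f$ satisfies \eqref{curveeq}.

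It follows that $Z_0\subset\overline{\varphi^{-1}(\Gamma)}$. The set $Z_0$ does not depend on $\varphi$, and a general projection maps any given variety of dimension at least two dominantly to $\PP^2$. Therefore $\dim Z_0\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm}]
Let $\eta$ be given by Theorem \ref{stable}, and put $c=\eta/5$. Embed $X$ by $A$, and apply Proposition \ref{curves} to the non-empty schemes $W_J=\bigcap_{j\in J}Y_j$ with $|J|=k+1$. Let $Z$ be the intersection of the resulting closed set with $X$. Since
\[
\min_{j\in J}\gamma_j\lambda_{Y_j}\leq c\lambda_{W_J}+O(1),
\]
with $\lambda_\emptyset=0$, every entire curve contained neither in $Z$ nor in any $Y_j$ satisfies \eqref{smalleq}. Theorem \ref{stable} now gives \eqref{maineq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{defcor}]
Apply Theorem \ref{mthm} with $k=n-2$ and $\ell=n$, and take $d_0\geq1/c$, so that $\gamma_j=1/d_j$. No $n+1$ of the $D_j$ meet. The integral in \eqref{maineq} is therefore $\sum_jm_f(r,D_j)/d_j+O(1)$. As $T_{f,D_j}=d_jT_{f,A}+O(1)$, the left-hand side of \eqref{maineq} is at least $\sum_j\delta_f(D_j)$.
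\end{proof}

\begin{remark}
The constant $2k$ in Theorem \ref{mthm} is optimal. Take $2k$ hyperplanes $H_j\subset\PP^k$ in general position, and let $L$ be the line joining $H_1\cap\cdots\cap H_k$ to $H_{k+1}\cap\cdots\cap H_{2k}$. Let $X=\PP^k\times\PP^1$, $A=\OO(1,1)$ and $Y_j=d(H_j\times\PP^1)$, with $d$ large. Each of the infinitely many lines $L\times\{y\}$ contains an entire curve omitting all $Y_j$, and for these curves the left-hand side of \eqref{maineq} equals $2k$.
\end{remark}

\begin{remark}
In Corollary \ref{defcor}, transversality cannot be weakened to general position, as multiples of the four coordinate planes of $\PP^3$ show. The exceptional curves are also necessary. Consider forms $F_1,F_2,F_3$ of degree $d$ on $\PP^3$ which restrict to $x_0^d,x_0^d,x_1^d$ on the line $x_2=x_3=0$. A general such triple defines transversal surfaces, and their complement contains a copy of $\CC^*$.
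\end{remark}

\section{Omitting divisors in different numerical classes}\label{omitsec}

Proposition \ref{local} came from part (b) of Lemma \ref{exact}. In the same way, part (a) gives the following inequality. We keep the domain $\Omega$ and the function $\chi$ fixed in Section \ref{stablesec}.

\begin{proposition}\label{local2}
For $k\geq1$ and $\tau>0$ there is a constant $C=C(k,\tau)$ with the following property. Let $\mu$ and $\nu$ be finite positive measures on $\Omega$, and let $u_1,\ldots,u_{2k+1}\in L^1(\Omega)$ be non-negative, with $\Delta u_j\geq\mu-\nu$. Then
\[
\int\chi\,d\mu\leq\tau\left(\mu(\Omega)+\sum_j\int_\Omega u_j\right)+C\left(\nu(\Omega)+\int_\Omega u_{(k+1)}\right).
\]
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $\mu^i,\nu^i,u^i_j$ with $C=i$, normalized by $\mu^i(\Omega)+\sum_j\int_\Omega u^i_j=1$. Then $\nu^i(\Omega)\to0$ and $\int_\Omega u^i_{(k+1)}\to0$. By (A), applied to $-u^i_j$, we may assume that $u^i_j\to u_j$ in $L^1_{\rm loc}(\Omega)$ and $\mu^i\to\mu$ vaguely. In the limit, $u_{(k+1)}=0$, $\Delta u_j\geq\mu$ for all $j$, and $\int\chi\,d\mu\geq\tau$. This contradicts Lemma~\ref{exact}(a).
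\end{proof}

\begin{proof}[Proof of Theorem \ref{omitthm}]
Embed $X$ by $A$. Let $Z\subset X$ be obtained from Proposition \ref{curves} for the $(k+1)$-fold intersections of the $D_j$. Let $f$ be contained neither in $Z$ nor in any $D_j$, let $U$ be as in the proof of Lemma \ref{potlem}, and put $T=\bar U$.

Since $2D_j-d_jA$ is ample, $\OO_X(D_j)$ has a smooth metric whose curvature is at least $d_j/2$ times that of $\OO_X(A)$. Trivializing $f^*\OO_X(D_j)$, we can write
\[
\frac2{d_j}\lambda_{D_j}\circ f=U_j-h_j+O(1)\quad\text{on }|z|\geq1,
\]
where $U_j$ is smooth, $\Delta U_j\geq\Delta U$, and $h_j$ is subharmonic. For $t\geq0$,
\[
\bar h_j(t)=\frac2{d_j}N_f(e^t,D_j)+O(1),\qquad\bar U_j(t)\leq2(\Lambda+1)T(t)+O(1).
\]
The last inequality holds because $(\Lambda+1)d_jA-D_j$ is ample. As in Lemma \ref{potlem}, we may arrange that $h_j$ is harmonic in the unit disc and that $u_j=U_j-h_j\geq0$.

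Put $w=u_{(k+1)}$, and let $V$ be $\sum_jh_j$ plus a constant chosen so that $\bar V\geq0$. Then $\Delta u_j\geq\Delta U-\Delta V$. Apply Proposition \ref{local2} to the functions $u_j^\theta$ and the measures $\Delta U^\theta$ and $\Delta V^\theta$, and average by means of \eqref{av1} and \eqref{av2}. This gives \eqref{concave} with
\[
\Psi=T,\qquad R=C_2\tau\Big(T+\sum_j\bar u_j\Big)+C_2C(\bar V+\bar w).
\]
We have $R=O(T+1)$ on $\RR$, so Lemma \ref{growth} applies.

By Proposition \ref{curves}, $\bar w\leq(8/d_0)T+O(1)$ outside a set of finite measure. If the conclusion of the theorem fails, then $\bar V\leq2\eta T$ for all large $t$. Hence, outside a set of finite measure,
\[
R\leq C_2\Big(\tau\big(1+2(2k+1)(\Lambda+1)\big)+C\big(2\eta+8/d_0\big)\Big)T+O(1).
\]
Choose first $\tau$, and then $\eta$ and $d_0$, so that the coefficient of $T$ is less than $\kappa$. These choices depend only on $k$ and $\Lambda$, and they contradict Lemma \ref{growth}.
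\end{proof}

\begin{proof}[Proof of Corollary \ref{omitcor}]
Choose a very ample divisor $A$ and a positive integer $a$ such that $aL_j-A$ and $aA-L_j$ are ample for all $j$. Let $d_0\geq1$ be an integer given by Theorem \ref{omitthm} for $k=n-2$ and $\Lambda=2a^2$, and put $e_0=ad_0$. For $e_j\geq e_0$, the integer $d_j=\lfloor e_j/a\rfloor$ satisfies $d_j\geq d_0$ and $ad_j\leq e_j\leq2ad_j$. Hence $D_j-d_jA$ and $\Lambda d_jA-D_j$ are nef, and Theorem \ref{omitthm} applies. An entire curve omitting every $D_j$ has $N_f(r,D_j)=0$ for all $j$, so it lies in $Z$.
\end{proof}

\end{document}
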